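\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\kk}[1]{|#1\rangle\!\rangle}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\CCZ}{\mathrm{CCZ}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
\title{Making Two-Party Quantum Protocols Device-Independent Using Oblivious Commands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quantum protocols give two distrustful parties guarantees that no classical protocol can offer, provided that each party trusts its own equipment. Device-independent protocols drop this assumption, and it has been open whether every distrustful task survives the change. We answer the question for two parties. Any two-party quantum protocol with classical inputs and outputs can be made device-independent, with an arbitrarily small loss $\epsilon$ in security and an overhead polynomial in its size and $1/\epsilon$. Each party needs one untrusted box, which may have been built by the opponent and may have arbitrary quantum memory. There are no computational or storage assumptions. In particular, device-independent weak coin flipping is possible with arbitrarily small bias. The optimal cheating probabilities for strong coin flipping and bit commitment are $1/\sqrt2$ and about $0.739$, the same as with trusted devices.
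\end{abstract}

\section{Introduction}
In distrustful cryptography, two parties carry out a joint task while each suspects the other of cheating. With trusted quantum devices, the basic tasks are well understood. Weak coin flipping, where the parties want opposite outcomes, is possible with arbitrarily small bias (Mochon 2007; Aharonov et al.\ 2016). The optimal cheating probability is $1/\sqrt2$ for strong coin flipping and about $0.739$ for bit commitment (Kitaev 2003; Chailloux and Kerenidis 2009; 2011).

Less is known when a cheater may also build the honest party's devices. Silman et al.\ (2011) gave a device-independent bit commitment with cheating probabilities $0.854$ and $0.75$, and a coin flip with bias about $0.337$. Aharon et al.\ (2016) matched this commitment using CHSH tests, and recorded as open whether device independence extends to all distrustful tasks. Arora, Sikora and Van Himbeeck (2024) lowered the bias of weak coin flipping to about $0.29$, assuming continuity conjectures. A recent preprint on stateful devices announces improved coin flipping and oblivious transfer protocols (arXiv:2612.22955). We do not compare constants with it, since ours meet the lower bounds for trusted devices. We know of no earlier device-independent weak coin flip whose bias tends to zero.

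There are also general results in other settings. Arqand, Kundu and Tan (2026) compile a class of protocols in which one honest party prepares and sends trusted states. Batra et al.\ (2026) obtain oblivious transfer and commitments from computational assumptions. Both works tolerate constant noise, which we do not consider.

In this paper we give a compiler for arbitrary interactive protocols which protects both parties unconditionally. The natural approach is to hide the real execution among tests (Reichardt, Unger and Vazirani 2013). The obstacle is that a party with one box must test it with the help of its opponent, whose messages can tell the box when the testing is over. We first certify a box under the condition that its commands look uniformly random. We then give two ways of running any party with such commands, and show that they can be used on the two sides of one protocol. Finally, we apply the compiler to coin flipping and bit commitment.

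\section{Notation and Background}
Distance means half the trace norm. An EPR pair is $(\ket{00}+\ket{11})/\sqrt2$. The real gate set $\mathcal G=\{H,Z,\CZ,\CCZ\}$ also generates $X$, CNOT and Toffoli gates.

A \emph{trusted party} has a user and a peer. It follows a fixed list of instructions of the following kinds:
\begin{itemize}
\item create a qubit $\ket0$, or apply a gate;
\item send a qubit to the peer, or receive one;
\item read a bit from the user or the peer into a new qubit;
\item measure a qubit in the standard basis, remove it, and write the result to the user or the peer.
\end{itemize}
Random choices and conditional operations are expressed by gates as usual. A dishonest peer releases the instructions one at a time. It may also stop the party, which then aborts. A \emph{protocol} is a pair of parties with an order of execution, and its size is its number of instructions. It is \emph{real} if its gates lie in $\mathcal G$. We treat real protocols first and remove this restriction later.

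A \emph{box} has a quantum memory of arbitrary finite dimension and a quantum instrument for each classical input. It returns classical outputs, and communicates only with its owner. Its memory may record everything that has happened to it. A \emph{device-independent protocol} has two classical owners, who have private randomness and one box each, and who exchange classical messages. The prescribed boxes share entanglement. Shielded boxes, secure laboratories and trusted randomness are the standard assumptions (Silman et al.\ 2011; Aharon et al.\ 2016). As in the latter work, boxes with clocks are handled by a fixed timetable, common to tests and real executions. Boxes are not reused after the protocol.

An \emph{environment} attacks one owner. It supplies that owner's box, with which it may be entangled, and then acts as both the peer and the user. In the ideal experiment, the box goes to a \emph{simulator}, which handles the peer messages of the environment and acts as the peer of the trusted party. The environment is then the user of the trusted party. The simulator does not see the user's inputs or outputs.

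\begin{defn}
A device-independent protocol $\epsilon$-realizes a protocol $\Pi$ if two conditions hold. With the prescribed boxes, honest owners have exactly the input-output behaviour of $\Pi$. For each owner there is a simulator such that, for every environment, the final states of the environment in the real and ideal experiments are within distance $\epsilon$.
\end{defn}

\section{Programs and Oblivious Hosts}
A \emph{program} has $n$ qubits and $T$ steps. Step $t$ receives a command $c_t$, a bit string of a prescribed length. At most $m$ of these lengths are nonzero. The \emph{history} $h=(c_1,\dots,c_t)$ determines the operation of step $t$. This is the identity, a gate of $\mathcal G$ on live qubits, or a standard measurement of a live qubit, whose result is returned. A qubit is live until it is measured, and $L_h$ is the set of live qubits after $h$. A \emph{processor} is a trusted device which runs the program on whatever $n$-qubit state it is given.

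A \emph{host} is any quantum process which issues the commands and receives the results. In our application it consists of an owner together with the environment. A host can be connected to a processor or to a box. When analyzing a run of a box, we add blank ancillas to its memory and make each step unitary. The output is written to a fresh register which is never touched again. This register is measured at measurement steps and ignored at other steps.

Testing alone does not make a box as good as a processor. Suppose that an owner passes the teleportation corrections sent by its peer to its box. The box can behave correctly until these corrections spell out a password, and then leak the owner's secrets. Tests are very unlikely to contain the password, but the peer can supply it in the real execution. The following condition excludes such attacks.

\begin{defn}
A host connected to a box is $\lambda$-oblivious if, just after each nonempty command is issued, the joint state of the history and the box's memory is within distance $\lambda$ of what it would be if all commands were independent and uniform.
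\end{defn}

This condition concerns only the marginal state seen by the box. The commands may be strongly correlated with the host's own data, and this is how they will carry information.

\section{Certifying a Single Box}
An owner tests its box against a \emph{witness}, a role played by the untrusted peer. The test proceeds gate by gate, as in Magniez et al.\ (2006). It is a constraint game (Cleve and Mittal 2014) built on the magic square (Mermin 1990; Peres 1990), so that honest boxes never fail.

Add a spare qubit $0$. For each $i\in L_h$ there are nine \emph{probes}, named after the operators
\[
\begin{matrix}
X_i & X_0 & X_iX_0\\
Z_0 & Z_i & Z_iZ_0\\
X_iZ_0 & Z_iX_0 & Y_iY_0 .
\end{matrix}
\]
We call $X_i$ and $Z_i$ the \emph{generators} of qubit $i$. There is a $\pm1$ variable $(h,p)$ for each probe $p$, and a variable $(h,\out)$ if $h$ ends with a measurement. A full command sequence $c$ has the following constraints for each prefix $h$, including the empty one. The next prefix, when there is one, is denoted by $h'$.
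\begin{enumerate}
\item[(C1)] In each square, every row and column has product $1$, except the last column, which has product $-1$.
\item[(C2)] For generators $P,P'$ of different live qubits, there is a constraint on $(h,P)$ and $(h,P')$ which all assignments satisfy.
\item[(C3)] Let $G$ be the gate leading from $h$ to $h'$, with $G=I$ for a measurement. For a generator $P$ of a qubit in $L_{h'}$, the matrix $G^{\top}PG$ is a multilinear polynomial in at most three generators of different qubits. The variable $(h',P)$ must equal this polynomial in the corresponding variables at $h$.
\item[(C4)] If the step from $h$ to $h'$ measures qubit $i$, then $(h',\out)=(h,Z_i)$.
\end{enumerate}
In (C3), $H$ exchanges $X_i$ and $Z_i$. The diagonal gates fix every $Z_i$, and send $X_1$ to $-X_1$, $X_1Z_2$, or $X_1(I+Z_2+Z_3-Z_2Z_3)/2$.

To run the test, the owner draws a uniform $c$. It then draws one of the $O(Tn^2)$ pairs consisting of a constraint and a variable in it, also uniformly. It sends $c$ and the constraint to the witness, who returns an assignment. If the variable is $(h,p)$, the owner runs the box through $h$ and then asks for probe $p$. If it is $(h,\out)$, the owner runs the box through $h$ and takes the last result. The test passes if the assignment satisfies the constraint and agrees with the box.

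The prescribed box holds halves of $n+1$ EPR pairs. It runs the program on $n$ of them and measures the probe. The prescribed witness applies the same gates to the other halves. Each constraint is an identity between commuting real observables, which the witness measures. Real observables give equal results on the two halves, and earlier measurements concern only qubits which are no longer used. So the test passes with certainty.

\begin{theorem}\label{thm:cert}
For every program and box, there is an extraction channel from the box's memory to an $n$-qubit register $Q$ with the following property. Suppose that the box, in state $\rho$, passes the test with probability at least $1-\delta$ with some witness. Take any $\lambda$-oblivious host which starts with the box in marginal state $\rho$. Replacing the box by a processor acting on the extracted register changes the final state of the host by at most
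\[
\kappa\sqrt\delta+3m\sqrt\lambda,\qquad\text{where }\kappa=O(n^5T^{3/2}).
\]
\end{theorem}

The appendix contains the proof. It will matter that the second term depends on $m$, and not on $n$ or $T$.

\section{Running a Party with Oblivious Commands}
We first remove quantum messages by teleportation. The result is a \emph{ported party}, which sends only bits but starts with some extra qubits, its ports. In an honest execution the ports are halves of EPR pairs shared with the peer. In an attack the environment chooses their state. This multiplies the size by a constant. It has no effect on security, because a simulator holding the ports can perform the Bell measurements and corrections itself.

We now replace a ported party by a classical \emph{controller} and a program. The method is gate teleportation (Gottesman and Chuang 1999) with the corrections hidden in auxiliary states, as in computation on encrypted data (Broadbent, Gutoski and Stebila 2013; Broadbent 2015). The states are prepared remotely, as in device-independent delegation (Hajdu\v sek, P\'erez-Delgado and Fitzsimons 2015; Gheorghiu, Kashefi and Wallden 2015).

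For a bit $b$, let \emph{basis $b$} consist of the four real states
\[
\phi_{b,o}=\CZ^b(Z^{o(1)}\otimes Z^{o(2)})\ket{{+}{+}},\qquad o\in\{0,1\}^2 .
\]
Fix a power of two $K$. A call to $\textsc{Prepare}(a)$, where $a$ is a bit known to the controller, uses $K$ new pairs of program qubits. Their EPR partners are supposed to be held by the peer, acting as a \emph{helper}.
\begin{enumerate}
\item The controller sends a uniform $b\in\{0,1\}^K$. The helper measures its $l$th pair in basis $b_l$ and reports the result $o_l$, for each $l$.
\item The controller draws $k\in[K]$ and $e\in\{0,1\}^K$ uniformly, and issues the command $(k,e,r)$ with $r=b_k\oplus a$. The program measures each pair $l\ne k$ in basis $e_l$, and applies $\CZ^r$ to pair $k$.
\item The controller aborts if some $l\ne k$ has $e_l=b_l$ and a result different from $o_l$.
\end{enumerate}
In an honest call, pair $k$ is left in the state $\phi_{a,o_k}$. We use two schedules for these calls.

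In the \emph{early schedule}, step 1 is carried out for all calls before the program starts. In the \emph{late schedule}, each call begins by issuing a uniform command $(k,e,r)$. The controller then sends a string $b$ which is uniform subject to $b_k=r\oplus a$, and checks the reports. For each $a$, the two schedules give the same distribution of $(b,k,e,r)$. After an abort, we let the controller finish the program privately with $a=0$ in all remaining calls.

The program's qubits are the ports and the pairs used by the calls. The controller keeps a Pauli operator $F$, initially $I$, such that the physical state of the data qubits is $F$ applied to the state of the ported party. Instructions are translated as follows.
\begin{itemize}
\item To create $\ket x$, where $x$ is $0$ or a bit being read, call $\textsc{Prepare}(0)$ and apply $H$ to the first qubit of the pair. Its factor in $F$ is $X^{o_k(1)\oplus x}$.
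\item Apply $H$, $Z$ or $\CZ$ directly, and conjugate $F$ by the gate.
\item Measure directly, and add the qubit's $X$ exponent in $F$ to the result.
\item Apply $\CCZ$ directly. If its qubits have $X$ exponents $u_1,u_2,u_3$, then
\[
\CCZ\cdot F=F'\cdot\CZ_{23}^{u_1}\,\CZ_{13}^{u_2}\,\CZ_{12}^{u_3}\cdot\CCZ
\]
for a known Pauli operator $F'$. To cancel a factor $\CZ^a$, call $\textsc{Prepare}(a)$, apply CNOT gates from the two data qubits to the resulting pair $\phi_{a,o}$, and measure the pair. Result $y$ multiplies the data state $\ket z$ by
\[
\tfrac12(-1)^{a(z_1+y_1)(z_2+y_2)+o\cdot(z+y)} .
\]
So $y$ is uniform, and the effect is $\CZ^a$ times a known Pauli operator.
\end{itemize}
The only nonempty commands are those of the calls. A party of size $s$ gives a program with $m\le3s$ and $n,T=O(sK)$, after padding with identity steps.

\begin{theorem}\label{thm:run}
The following hold for every ported party.
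\begin{enumerate}
\item[(a)] With a processor, the prescribed EPR pairs and an honest helper, the controller behaves exactly like the party.
\item[(b)] With a processor whose initial state is chosen by the environment, the controller can be simulated within distance $2m/\sqrt K$. The simulator receives the $n$ qubits, gives the ports to the party, and acts as its peer.
\item[(c)] With any box and environment, the late schedule is $0$-oblivious and the early schedule is $m\sqrt{m/K}$-oblivious.
\end{enumerate}
Parts (a) and (b) hold for both schedules.
\end{theorem}

\begin{proof}
Part (a) follows from the invariant for $F$.

For (b), the processor's operations commute with the environment's reply. We may therefore assume in both schedules that $k$ and $e$ are drawn after the reports arrive. Consider one call, and let $S=\{l:e_l=b_l\}$, a uniform subset of $[K]$. The projectors onto $\phi_{b_l,o_l}$ act on different pairs. They split the state into orthogonal components, indexed by the set $W$ of pairs on which the projector fails. Since the pairs $l\ne k$ are discarded, the call is equivalent to measuring $W\setminus\{k\}$ and aborting if it meets $S$.

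Modify the call so that, if it has not aborted, it also tests pair $k$ before applying $\CZ^r$, and aborts if $k\in W$. The two versions have isometric extensions which agree except where $k\in W$ and $(W\setminus\{k\})\cap S=\emptyset$. For any input state, this part has squared norm at most
\[
\max_{w\ge1}\frac wK\,2^{1-w}=\frac1K .
\]
Modifying all calls therefore changes the final state by at most $2m/\sqrt K$.

The abort rule of a modified call does not involve $a$. If the call succeeds, it produces exactly $\phi_{a,o_k}$, unentangled with everything else. The invariant for $F$ then holds, so all bits written are those of the ported party. The simulator sends uniform strings $b$, draws $k$ and $S$, measures $W$, and stops the party if $W$ meets $S\cup\{k\}$. It relays the party's messages and releases its instructions in step with the controller. This reproduces the modified experiment exactly.

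For (c), the late schedule draws its commands independently and uniformly. For the early schedule we use the entropy argument for random access codes (Nayak 1999). Let $\mathbf b$ be the list of all strings sent in step 1, and let $V$ consist of the history and the box's memory. Initially $I(\mathbf b:V)=0$. The environment's operations do not change the marginal state of $(\mathbf b,V)$, and steps of the box are channels on $V$. Appending the independent values $k,e$ adds no information, and appending the classical bit $r$ adds at most one bit.

Hence, just before any call, $I(\mathbf b:Va)\le m$. The bits $b_l$ of that call are independent, so $\sum_l I(b_l:Va)\le m$. By Pinsker's inequality, $(V,a,b_l)$ is within distance $\sqrt{I(b_l:Va)}$ of $(V,a)$ together with an independent uniform bit. The pair $(k,e)$ is independent of all these systems. Averaging over $k$ shows that $(V,k,e,b_k\oplus a)$ is within distance $\sqrt{m/K}$ of $V$ together with a uniform command. Between calls, $V$ evolves by the same channel as under uniform commands, so the errors of the $m$ calls add.
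\end{proof}

\section{Compiling a Protocol}
Each box now has several roles. It runs its owner's program, and it serves as a witness and a helper for the peer. In the last two roles it receives strings chosen by the peer, which could contain a password. We deal with this by treating the owners differently. Alice uses the late schedule, and her helper is made part of Bob's certified program. Bob uses the early schedule, so Alice's box finishes helping him before she reveals whether she will test it.

Let $\mathsf A$ and $\mathsf B$ be the ported parties of a real protocol of size $s$. Alice's program is the translation of $\mathsf A$ with the late schedule and parameter $K_A$. Let $\mathsf B^+$ be $\mathsf B$ with the helper's instructions inserted at each of Alice's calls. These instructions read $b_l$, apply $\CCZ$ to it and two new ports, apply $H$ to these ports, and measure them. Thus $\mathsf B^+$ is a real ported party of size $O(sK_A)$. Bob's program is its translation with the early schedule and parameter $K_B$.

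The prescribed boxes share many \emph{batches} of EPR pairs. In a batch, the qubits of Alice's program are paired with the ports of $\mathsf B^+$. Every other qubit of Bob's program, and each spare qubit, has a separate partner in the opposite box.

Alice draws a secret uniform $J\in[N_A]$. The owners then repeat the following for rounds $i=1,\dots,J$.
\begin{enumerate}
\item Bob draws a secret uniform $J'\in[N_B]$. For $j=1,\dots,J'$, both boxes are told to move to a new batch. If $j<J'$, Bob tests his box, with Alice's box as the witness. If $j=J'$, he says ``go''.
\item Bob sends fresh strings $b$ for all his calls. Alice passes them to her box, which acts as the helper, and she returns its reports.
\item If $i<J$, Alice tests her box on the current batch, with Bob's box as the witness. If $i=J$, she says ``go'', and both owners run their controllers on this batch.
\end{enumerate}
An owner aborts if its test fails, if a message is missing or malformed, or if the peer exceeds the bound $N_A$ or $N_B$. Secret stopping times are also used by Reichardt, Unger and Vazirani (2013) and Aharon et al.\ (2016).

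\begin{theorem}\label{thm:main}
For every real protocol of size $s$ and every $\epsilon\in(0,1)$, there are parameters for which this construction $\epsilon$-realizes the protocol. The owners and prescribed boxes use time, communication and entanglement polynomial in $s$ and $1/\epsilon$.
\end{theorem}

\begin{proof}
In an honest execution, Bob's tests use untouched batches. Step 2 does not touch Alice's program qubits, her spare qubit, or their partners. So all tests pass. Applying Theorem~\ref{thm:run}(a) to $\mathsf B^+$ and then to $\mathsf A$ gives the required behaviour.

The simulator plays the honest owner, using the supplied box, until both sides have said ``go'' in the same round. This requires none of the user's inputs. It then applies the extraction channel and continues as in Theorem~\ref{thm:run}(b). It performs the teleportations itself, and on Bob's side it also performs the helper's instructions in $\mathsf B^+$. The real and ideal experiments can differ only on branches which reach this final run.

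Suppose Alice is honest. Consider the auxiliary experiment in which she tests in all $N_A$ rounds. Let $p_i$ be the probability that she reaches step 3 of round $i$, and let $f_i$ be the probability that she reaches it and the test fails. A failure ends the experiment, so $\sum_i f_i\le1$.

Given $J=i$, the real experiment reaches this point with the same probability $p_i$ and in the same state. In that state the box fails the test with probability $f_i/p_i$, with the environment as witness. Theorems~\ref{thm:cert} and~\ref{thm:run}, followed by the Cauchy--Schwarz inequality, bound the total distance by
\begin{equation}\label{eq:alice}
\frac1{N_A}\sum_{i:p_i>0}p_i\left(\kappa_A\sqrt{f_i/p_i}+\frac{2m_A}{\sqrt{K_A}}\right)
\le\frac{\kappa_A}{\sqrt{N_A}}+\frac{2m_A}{\sqrt{K_A}} .
\end{equation}

Suppose Bob is honest, and fix a round. Apply the same argument to $J'$, starting each comparison just before he says ``go''. His strings $b$ are drawn after this moment, and his box receives no input until Alice's announcement in step 3. If she does not say ``go'', the branch contributes nothing to the difference arising from this round. For the comparison, we mark such a branch and treat it as an abort.

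The resulting host follows the early schedule, so Theorem~\ref{thm:run}(c) applies without conditioning on Alice's announcement. Extraction commutes with step 2, which does not touch Bob's box. Removing the marked branches cannot increase the distance. Summing over at most $N_A$ rounds gives the bound
\begin{equation}\label{eq:bob}
N_A\left(\frac{\kappa_B}{\sqrt{N_B}}+\frac{3m_B^{7/4}}{K_B^{1/4}}+\frac{2m_B}{\sqrt{K_B}}\right)
\le N_A\left(\frac{\kappa_B}{\sqrt{N_B}}+\frac{5m_B^2}{K_B^{1/4}}\right).
\end{equation}

Here $m_A=O(s)$. The quantities $\kappa_A$ and $m_B$ are polynomial in $s$ and $K_A$, and do not depend on $K_B$. Choose, in this order, the least powers of two with
\begin{align*}
K_A&\ge(4m_A/\epsilon)^2, & N_A&\ge(2\kappa_A/\epsilon)^2,\\
K_B&\ge(10N_Am_B^2/\epsilon)^4, & N_B&\ge(2N_A\kappa_B/\epsilon)^2 .
\end{align*}
All four are polynomial in $s$ and $1/\epsilon$, and both \eqref{eq:alice} and \eqref{eq:bob} are at most $\epsilon$.
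\end{proof}

The restriction to real protocols has no effect on cheating probabilities. Adding the gate $\CS=\mathrm{diag}(1,1,1,i)$ makes $\mathcal G$ universal. With ancillas, any gate on a bounded number of qubits can then be approximated within $\xi$ by $\mathrm{polylog}(1/\xi)$ gates (Kitaev 1997). Lemma~\ref{lem:real} in the appendix removes $\CS$ at constant overhead, without giving a cheater any new joint distribution of classical inputs, outputs and guesses. So every two-party protocol has a device-independent version in which the honest statistics change by at most $\epsilon$ and every cheating probability grows by at most $\epsilon$.

\section{Coin Flipping and Bit Commitment}
We apply the compiler to three tasks. In coin flipping, honest parties output the same uniform bit. In the strong version, a cheater tries to make the honest party output a chosen value. In the weak version, Alice tries only for $0$ and Bob only for $1$. The bias is the larger cheating probability minus $1/2$. In bit commitment, a cheating Bob tries to guess a uniform committed bit before it is revealed. A cheating Alice tries to reveal a uniform bit which is chosen after the commitment.

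We use the following results for trusted devices. For every $\epsilon>0$, there are protocols in which both cheating probabilities are at most
\begin{itemize}
\item $1/2+\epsilon$ for weak coin flipping (Mochon 2007; Aharonov et al.\ 2016);
\item $1/\sqrt2+\epsilon$ for strong coin flipping (Chailloux and Kerenidis 2009);
\item $\gamma+\epsilon$ for bit commitment, where $\gamma\approx0.739$ (Chailloux and Kerenidis 2011).
\end{itemize}
No strong coin flip has both cheating probabilities below $1/\sqrt2$ (Kitaev 2003), and no commitment has both below $\gamma$ (Chailloux and Kerenidis 2011).

\begin{theorem}\label{thm:tasks}
For every $\epsilon>0$, there are perfectly correct device-independent protocols, with one box per party, whose cheating probabilities are at most $1/2+\epsilon$ for weak coin flipping, $1/\sqrt2+\epsilon$ for strong coin flipping, and $\gamma+\epsilon$ for bit commitment. All three constants are optimal.
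\end{theorem}

\begin{proof}
Take the trusted protocols above with error $\xi$. Lemma~\ref{lem:exact} in the appendix puts them over $\mathcal G\cup\{\CS\}$ so that honest parties still always agree. Apply Lemma~\ref{lem:real}, and then Theorem~\ref{thm:main} with error $\xi$. The cheating probabilities grow by $O(\xi)$, and the honest coins are within $O(\xi)$ of uniform.

It remains to make the coins exactly uniform. For the strong coin, Alice announces a uniform bit at the start, and it is added to the outcome. For the weak coin, let $q\ge1/2$ be the larger honest winning probability. When the favoured owner wins, it concedes with probability $1-1/(2q)=O(\xi)$. Taking $\xi$ small proves the upper bounds.

For optimality, a device-independent protocol with its prescribed boxes is a trusted protocol in which Alice first distributes the entanglement. Every attack on that protocol is also a device-independent attack, so the trusted lower bounds apply. In weak coin flipping, honest play already wins with probability $1/2$.
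\end{proof}

The number of boxes cannot be reduced. If one owner has no box, the other box can be replaced by a classical random process, and classical coin flipping allows one party to cheat perfectly.

\section{Conclusions}
For two-party tasks with classical inputs and outputs, distrusting the devices does not change the achievable cheating probabilities. One box per party is enough, because both parties can be run with commands that their own boxes cannot distinguish from random. This gives weak coin flipping with vanishing bias, and optimal strong coin flipping and bit commitment.

The construction is not practical. Its polynomial overhead has a high degree, and the prescribed boxes are noiseless quantum computers. With polynomial resources the simulation error is inverse polynomial, and we do not know whether it can be made negligible. We have also not treated more than two parties.

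\section{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Aharon, N.; Massar, S.; Pironio, S.; and Silman, J. 2016. Device-independent bit commitment based on the CHSH inequality. arXiv:1511.06283.

Aharonov, D. 2003. A simple proof that Toffoli and Hadamard are quantum universal. arXiv:quant-ph/0301040.

Aharonov, D.; Chailloux, A.; Ganz, M.; Kerenidis, I.; and Magnin, L. 2016. A simpler proof of the existence of quantum weak coin flipping with arbitrarily small bias. \emph{SIAM J. Comput.} 45.

Arora, A. S.; Sikora, J.; and Van Himbeeck, T. 2024. Improving device-independent weak coin flipping protocols. arXiv:2404.17079.

Arqand, A.; Kundu, S.; and Tan, E. Y.-Z. 2026. Flexible rigidity: Compiling generic trusted-preparation protocols into sequential device-independent protocols. arXiv:2610.00444.

arXiv:2612.22955. 2026. How to analyse stateful device independent adversaries: improved coin flipping and oblivious transfer protocols.

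Batra, R.; Chen, Z.; Jain, R.; and Zhang, Y. 2026. Robust and leakage-resilient device-independent oblivious transfer in MiniQCrypt. arXiv:2610.01421.

Broadbent, A. 2015. Delegating private quantum computations. \emph{Can. J. Phys.} 93.

Broadbent, A.; Gutoski, G.; and Stebila, D. 2013. Quantum one-time programs. In \emph{CRYPTO}.

Chailloux, A., and Kerenidis, I. 2009. Optimal quantum strong coin flipping. In \emph{FOCS}.

Chailloux, A., and Kerenidis, I. 2011. Optimal bounds for quantum bit commitment. In \emph{FOCS}.

Childs, A. M., and Wiebe, N. 2012. Hamiltonian simulation using linear combinations of unitary operations. \emph{Quantum Inf. Comput.} 12.

Cleve, R., and Mittal, R. 2014. Characterization of binary constraint system games. In \emph{ICALP}.

Gheorghiu, A.; Kashefi, E.; and Wallden, P. 2015. Robustness and device independence of verifiable blind quantum computing. arXiv:1502.02571.

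Gottesman, D., and Chuang, I. L. 1999. Demonstrating the viability of universal quantum computation using teleportation and single-qubit operations. \emph{Nature} 402.

Gowers, W. T., and Hatami, O. 2017. Inverse and stability theorems for approximate representations of finite groups. \emph{Sb. Math.} 208.

Hajdu\v sek, M.; P\'erez-Delgado, C. A.; and Fitzsimons, J. F. 2015. Device-independent verifiable blind quantum computation. arXiv:1502.02563.

Kitaev, A. 1997. Quantum computations: algorithms and error correction. \emph{Russian Math. Surveys} 52.

Kitaev, A. 2003. Quantum coin-flipping. Talk at \emph{QIP}.

Magniez, F.; Mayers, D.; Mosca, M.; and Ollivier, H. 2006. Self-testing of quantum circuits. arXiv:quant-ph/0512111.

Marriott, C., and Watrous, J. 2005. Quantum Arthur--Merlin games. \emph{Comput. Complexity} 14.

McKague, M.; Mosca, M.; and Gisin, N. 2009. Simulating quantum systems using real Hilbert spaces. \emph{Phys. Rev. Lett.} 102.

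Mermin, N. D. 1990. Simple unified form for the major no-hidden-variables theorems. \emph{Phys. Rev. Lett.} 65.

Mochon, C. 2007. Quantum weak coin flipping with arbitrarily small bias. arXiv:0711.4114.

Natarajan, A., and Vidick, T. 2017. A quantum linearity test for robustly verifying entanglement. In \emph{STOC}.

Nayak, A. 1999. Optimal lower bounds for quantum automata and random access codes. In \emph{FOCS}.

Peres, A. 1990. Incompatible results of quantum measurements. \emph{Phys. Lett. A} 151.

Reichardt, B. W.; Unger, F.; and Vazirani, U. 2013. Classical command of quantum systems. \emph{Nature} 496.

Silman, J.; Chailloux, A.; Aharon, N.; Kerenidis, I.; Pironio, S.; and Massar, S. 2011. Fully distrustful quantum bit commitment and coin flipping. \emph{Phys. Rev. Lett.} 106. arXiv:1101.5086.
\par\endgroup

\section{Appendix: Proofs}
We first prove Theorem~\ref{thm:cert}. Lemma~\ref{lem:words} shows that the probes multiply approximately like Pauli operators. Lemma~\ref{lem:step} uses this to compare one step of the box with one step of the processor. All constants in $O(\cdot)$ are absolute.

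Let $D$ be the box's memory, including its ancillas. For a variable $v$, let $U$ be the unitary performed by the box in answering it, starting from the beginning of the program. Put $A_v=U^\dagger ZU$, where $Z$ acts on the answer. Thus $A_v^2=I$. Since output registers are never touched again,
\begin{equation}\label{eq:commute}
A_{g,\out}\text{ commutes with all observables at $h$ whenever $g$ is a prefix of $h$.}
\end{equation}
In particular, earlier measurements do not affect the statistics of the test.

Let $\psi$ purify the state of the box and the witness. We may assume that the witness measures projectively and always satisfies the constraint. Fix $c$, and let $\delta_c$ be the failure probability given $c$. For each constraint $C$, the witness has commuting observables $B_{C,v}$ which satisfy it. The quantity $\|A_v\psi-B_{C,v}\psi\|^2$ is four times the probability of disagreement. Hence, for every pair $(C,v)$,
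\begin{equation}\label{eq:mirror}
\|A_v\psi-B_{C,v}\psi\|\le\eta,\qquad\text{where }\eta^2=O(Tn^2\delta_c).
\end{equation}

The matrices $\sigma=\prod_{i\in L_h}X_i^{u_i}Z_i^{v_i}$ form an orthonormal basis $\mathcal P_h$ of the real matrices on $L_h$, under the normalized trace inner product. Define
\[
A_h(\sigma)=\prod_{i\in L_h}A_{h,X_i}^{u_i}A_{h,Z_i}^{v_i},
\]
with the qubits in increasing order, and extend $A_h$ linearly. Let $|M|$ be the sum of the absolute values of the coefficients of $M$ in this basis. Then $\|A_h(M)\|\le|M|$.

\begin{lemma}\label{lem:words}
(a) If $R$ acts on $D$ and $w$ is a product of $\ell$ observables $A_v$ belonging to $c$, then $\|Rw\psi\|\le\|R\psi\|+\|R\|\ell\eta$.

(b) For every prefix $h$ of $c$ and all real matrices $M,N$ on $L_h$,
\[
\|(A_h(M)A_h(N)-A_h(MN))\psi\|=O(n^3\eta)\,|M|\,|N| .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:mirror} to the letters of $w$ from right to left. This shows that $w\psi$ is within $\ell\eta$ of $w'\psi$, where $w'$ is a product of the witness's observables. The unitary $w'$ commutes with $R$, which gives (a).

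If all letters belong to one constraint, the same replacement produces commuting observables which satisfy it. So any polynomial identity of bounded size implied by one constraint holds on $\psi$ up to $O(\eta)$. This includes commutation of its variables. By (a), using such an identity to replace a subword, inside a word of length $\ell$ applied to $\psi$, costs $O(\ell\eta)$.

Write $s_{ij}$ for the observables of one magic square. A bounded number of these replacements gives, on $\psi$,
\begin{align*}
s_{11}s_{22}&=s_{21}(s_{21}s_{11})(s_{22}s_{12})s_{12}
\approx s_{21}s_{31}s_{32}s_{12}\approx s_{21}s_{33}s_{12}\\
&\approx-s_{21}s_{23}s_{13}s_{12}
\approx-s_{21}(s_{21}s_{22})(s_{11}s_{12})s_{12}=-s_{22}s_{11}.
\end{align*}
Thus $A_{h,X_i}$ and $A_{h,Z_i}$ anticommute on $\psi$ up to $O(\eta)$. By (C2), generators of different qubits commute on $\psi$ up to $O(\eta)$. For $\sigma,\tau\in\mathcal P_h$, sorting $A_h(\sigma)A_h(\tau)$ into $A_h(\sigma\tau)$ takes $O(n^2)$ exchanges in a word of length $O(n)$. Bilinearity gives (b).
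\end{proof}

We extract qubits with the usual isometry for approximate representations (Gowers and Hatami 2017; compare Natarajan and Vidick 2017). Let $Q$ and $Q'$ each have one qubit for every $i\in L_h$. Let $\kk M$ be the result of applying $M$ to the $Q$ halves of EPR pairs on $QQ'$. Define
\[
\Phi_h=2^{-|L_h|}\sum_{\sigma\in\mathcal P_h}A_h(\sigma)\otimes\kk{\sigma^\top}.
\]
The $4^{|L_h|}$ vectors $\kk{\sigma^\top}$ are orthonormal, so $\Phi_h$ is an isometry. For the same reason, changing each $A_h(\sigma)\psi$ by at most $\beta$ changes $\Phi_h\psi$ by at most $\beta$. Let $\mathcal E_h$ apply $\Phi_h$ and discard $DQ'$. The extraction channel of Theorem~\ref{thm:cert} is $\mathcal E_\varnothing$, which depends only on the box's operations.

From now on, at history $h$ we describe the memory after undoing the box's unitaries along $h$. This change of basis is controlled by the history and preserves distances. In this description, a gate or identity step does nothing to $D$, and a measurement step measures $A_{h',\out}$.

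\begin{lemma}\label{lem:step}
Let $h,h'$ be consecutive prefixes of $c$. The box's step followed by $\mathcal E_{h'}$, and $\mathcal E_h$ followed by the processor's step, have isometric extensions $\Gamma$ and $\Gamma'$ with
\[
\|(\Gamma-\Gamma')\psi\|=O(n^4\eta).
\]
The operator $\Delta_{h'}=(\Gamma-\Gamma')^\dagger(\Gamma-\Gamma')$ is a polynomial in the observables at $h$ and $h'$, and does not depend on the rest of $c$.
\end{lemma}

\begin{proof}
Suppose first that the step applies a gate $G$, possibly $I$, and write $\sigma^G=G^\top\sigma G$. For $\sigma\in\mathcal P_h$, this matrix has at most $64$ nonzero coefficients, whose squares sum to $1$. So $|\sigma^G|\le8$. Let
\[
d(\sigma)=\|(A_{h'}(\sigma)-A_h(\sigma^G))\psi\| .
\]
Write $\sigma=\tau P$, where $P$ is its last generator. Then
\[
A_{h'}(\tau)A_{h',P}\psi\approx A_h(\tau^G)A_{h',P}\psi
\approx A_h(\tau^G)A_h(P^G)\psi\approx A_h(\sigma^G)\psi .
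\]
The three errors are at most $d(\tau)+9\eta$ by Lemma~\ref{lem:words}(a), $O(\eta)$ by (C3), and $O(n^3\eta)$ by Lemma~\ref{lem:words}(b). Induction gives $d(\sigma)=O(n^4\eta)$.

The sum defining $\Phi_h$ is unchanged if $\mathcal P_h$ is replaced by any real orthonormal basis, such as $\{\sigma^G\}$. Since $(G\otimes G)\kk M=\kk{GMG^\top}$, we get
\[
(G_Q\otimes G_{Q'})\Phi_h=2^{-|L_h|}\sum_\sigma A_h(\sigma^G)\otimes\kk{\sigma^\top}.
\]
We can therefore take $\Gamma=\Phi_{h'}$ and $\Gamma'=(G_Q\otimes G_{Q'})\Phi_h$. The extra gate acts on a discarded register.

Now suppose that the step measures qubit $i$. For $\sigma\in\mathcal P_{h'}$, constraints (C2)--(C4) turn the word $A_h(X_i^uZ_i^v\sigma)$ into
\[
A_{h,X_i}^u\,A_{h'}(\sigma)\,A_{h',\out}^v
\]
with $O(n)$ replacements. Let $\tilde\Phi$ be $\Phi_h$ with these new coefficients, so that $\|(\tilde\Phi-\Phi_h)\psi\|=O(n^2\eta)$. For a bit $o$, put
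\[
E_o=\tfrac12\big(I+(-1)^oA_{h',\out}\big),\qquad
\Theta_o=\tfrac1{\sqrt2}\sum_{u}A_{h,X_i}^u\otimes\ket{o\oplus u}_{Q'_i}.
\]
We have $\bra o_{Q_i}\kk{Z^vX^u}=(-1)^{vo}\ket{o\oplus u}/\sqrt2$. Summing over $v$ gives
\[
\bra o_{Q_i}\tilde\Phi=\Theta_o\Phi_{h'}E_o .
\]
The map $\Theta_o$ is an isometry which involves only discarded registers. So we can take
\[
\Gamma=\sum_o\Theta_o\Phi_{h'}E_o\otimes\ket{o,o},\qquad
\Gamma'=\sum_o\bra o_{Q_i}\Phi_h\otimes\ket{o,o},
\]
where one copy of $o$ is returned and the other is discarded. Then $\|(\Gamma-\Gamma')\psi\|=\|(\tilde\Phi-\Phi_h)\psi\|$. In both cases, the claim about $\Delta_{h'}$ can be read off the formulas.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Call a joint state of the history, $D$ and any other registers \emph{regular} if the history is classical and its joint marginal with $D$ is the one produced by independent uniform commands.

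Consider a regular state $\omega$ just before a step is executed. The outputs of the two channels in Lemma~\ref{lem:step} are within distance $\sqrt{\mathrm{Tr}(\Delta\omega)}$, where $\Delta$ applies $\Delta_{h'}$ at history $h'$. Given $h'$, the state of $D$ is $\rho$ dephased by the earlier output observables. By \eqref{eq:commute}, these commute with $\Delta_{h'}$. Therefore
\[
\mathrm{Tr}(\Delta\omega)=\mathbb E_c\bra\psi\Delta_{h'}\ket\psi=O(n^{10}T\delta).
\]
So on a regular state, moving the extraction across one step costs $O(n^5\sqrt{T\delta})$.

Divide the program into stages, starting a new stage at each nonempty command. Within a stage the host supplies no information, so its operations can be postponed to the end of the stage. A state which is regular at the start of a stage stays regular under the box's steps throughout that stage. An initial stage without a nonempty command starts in a regular state.

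At the start of any other stage, obliviousness and Uhlmann's theorem give a regular state within distance $\sqrt{2\lambda}$ of the true joint state. Here we dephase the history of the extension if necessary. Moving the extraction across a stage of $t$ steps therefore costs at most
\[
O(tn^5\sqrt{T\delta})+2\sqrt{2\lambda}.
\]
The host's operations leave the existing history unchanged and commute with extraction. We may add an extraction after the last step, since this does not affect the host. Moving it back to the start, one stage at a time, costs at most $O(n^5T^{3/2})\sqrt\delta+3m\sqrt\lambda$.
\end{proof}

The last two lemmas concern trusted protocols. The first uses the standard real encoding (Aharonov 2003; McKague, Mosca and Gisin 2009).

\begin{lemma}\label{lem:real}
A protocol of size $s$ over $\mathcal G\cup\{\CS\}$ can be replaced by a real protocol of size $O(s)$ with the same honest behaviour. For every dishonest peer in the new protocol, there is one in the old protocol which gives the same joint distribution of the honest user's inputs and outputs and the peer's classical outputs.
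\end{lemma}

\begin{proof}
Alice first prepares $(\ket{00}-\ket{11})/\sqrt2$ and sends one half to Bob. Each party replaces $\CS$ by a doubly controlled $XZ$ on its half, which is a $\CCZ$ followed by a Toffoli gate. As $XZ=-iY$, all later operations of the party commute with $Y$ on this qubit. We may therefore measure $Y$ at the start. Depending on the result, the party runs either its original circuit or the complex conjugate.

Honest parties obtain equal results, and conjugating an entire experiment preserves its classical statistics. For a dishonest peer, the corresponding peer in the old protocol samples the honest party's result and prepares the conditional state of the attack. It then runs the attack, conjugating this state and all its own operations if the result calls for it.
\end{proof}

Approximating gates could make honest parties disagree with small probability. We repair this using a linear combination of unitaries (Childs and Wiebe 2012) and alternating measurements (Marriott and Watrous 2005). In the three protocols that we use, Alice ends with a bit $x$ unless she is stopped. This is her coin outcome or her committed bit. We use the usual convention that a party who detects cheating in a weak coin flip declares itself the winner, also when the flip is a subroutine.

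\begin{lemma}\label{lem:exact}
For all small $\xi>0$, each such protocol can be replaced by one over $\mathcal G\cup\{\CS\}$ in which an honest execution always ends with Bob outputting $x$. The honest distribution changes by $O(\xi)$, and the cheating probabilities grow by $O(\xi)$.
\end{lemma}

\begin{proof}
Defer all measurements to the end, and approximate the gates with total error $\xi$. This changes every probability by $O(\xi)$. Now let Alice finish by sending $x$ and all her qubits to Bob. He omits his final measurement and outputs $x$ if the following test passes. Otherwise he aborts.

Let $U$ be the whole approximated honest circuit, let $P$ project onto Alice's result $x$, and put $v=PU\ket0$. For a commitment, $U$ includes the preparation of $x$, and $P=I$. An honest Bob holds $v/\|v\|$, and $p=\|v\|^2\ge1/3$. Let
\[
M=\tfrac12\big(pI-\ket v\bra v\big).
\]
There is an exact circuit $W$ with $\bra0W\ket0=M$, where the zeros refer to its ancillas. To see this, note that $\ket v\bra v=P\cdot U\ket0\bra0U^\dagger\cdot P$ is a product of three projectors. Each is implemented by setting a flag when it fails. The scalar $p=\bra0U^\dagger PU\ket0$ is implemented in the same way on ancillas. To control these two circuits, it suffices to control the setting of the flags, since $U$ and $U^\dagger$ otherwise cancel. Selecting between them with a qubit prepared in $\ket+$ and projected onto $\ket-$ gives $M$.

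Bob applies $W$ and rejects if the ancillas are all zero. He then applies $W^\dagger$ and rejects unless they are all zero. The accepting operator is $I-M^2$. It fixes $v$ and multiplies the orthogonal complement by $1-p^2/4$. After $O(\log(1/\xi))$ repetitions, $v$ still passes with certainty, and a unit vector $y$ passes with probability at most $|\langle v|y\rangle|^2/p+\xi$.

The original protocol is perfectly correct, so $v/\|v\|$ is within $O(\xi)$ of the subspace in which Bob's omitted measurement gives $x$. Hence any state passes the test with probability at most $O(\xi)$ above its probability of giving $x$ in that measurement. This bounds Alice's cheating probability. Bob gains nothing from the new ending, since Alice's coin is already fixed and the commit phase is unchanged.
\end{proof}

\end{document}
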